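\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sg}{\Sigma}
\newcommand{\s}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A boxing inequality for $k$-convex hypersurfaces]
{A boxing inequality and a diameter bound for $k$-convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gustin's boxing inequality states that a domain in $\R^{n+1}$ can be covered by balls for which the sum of the $n$th powers of the radii is controlled by the boundary area. We prove the corresponding inequality for the total mean curvatures of orders $k\le n-1$: the intrinsic $(n-k)$-dimensional Hausdorff content of a closed immersed $k$-convex hypersurface is at most a dimensional constant times the integral of $\s_k$. It follows that the integral of $\s_{n-1}$ bounds the intrinsic diameter and all covering numbers of a closed connected $(n-1)$-convex hypersurface. The proof uses a weighted Minkowski formula, whose weight is a convex function obtained by optimal transport from a curvature measure, and an induction on $k$.
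\end{abstract}

\maketitle

\section{Introduction}

Let $X:\Sg^n\to\R^{n+1}$ ($n\ge2$) be a smooth immersed hypersurface without boundary, with a unit normal $\nu$. Its principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ are normalized to be positive on a round sphere with the outward normal. The $j$th mean curvature is
\[
\s_j=\sum_{i_1<\dots<i_j}\kappa_{i_1}\cdots\kappa_{i_j},\qquad \s_0=1 .
\]
We call $\Sg$ \emph{$k$-convex} if $\s_1,\dots,\s_k\ge0$ everywhere. Thus $0$-convexity is no condition and $1$-convexity is mean convexity. A smooth domain is $k$-convex if its boundary is $k$-convex for the outward normal.

When $\Sg$ bounds a convex body, $\int_\Sg\s_k\,da$ is a multiple of the mean volume of the $(n-k)$-dimensional projections of the body; see \cite{Sch14}. The subject of this paper is whether this integral still controls the $(n-k)$-dimensional size of $\Sg$ when $\Sg$ is only $k$-convex.

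\subsection{Hausdorff content and total mean curvatures}\

The question has mostly been studied through the Alexandrov--Fenchel inequalities
\begin{equation}\label{AF}
\Big(\int_\Sg\s_{k-1}\,da\Big)^{\frac1{n-k+1}}\le C\Big(\int_\Sg\s_k\,da\Big)^{\frac1{n-k}},\qquad 1\le k\le n-1,
\end{equation}
which hold for convex bodies with the constant of the ball. Their extension to $k$-convex domains was taken up by Trudinger \cite{Tru94}. Guan and Li \cite{GL09} proved the sharp inequalities for star-shaped $k$-convex domains. Without star-shapedness, Chang and Wang \cite{CW13} obtained \eqref{AF} with a dimensional constant, under the stronger hypothesis of $(k+1)$-convexity. Under the same hypothesis, sharp bounds for the enclosed volume are due to Chang and Wang \cite{CW14} and Qiu \cite{Qiu15}. More recent sharp results treat spiral-star-shaped domains \cite{Li26}, a class of axisymmetric hypersurfaces \cite{SW26}, and the two top quermassintegrals of embedded $(n-1)$-convex spheres \cite{LL26}.

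Inequalities of this type say little about thin hypersurfaces. Consider the ellipsoid with $n-k$ semi-axes equal to $1$ and the remaining ones equal to $\ve$. As $\ve\to0$, its volume and all the integrals $\int\s_j\,da$ with $j<k$ tend to zero, while $\int\s_k\,da$ has a positive limit. The notion of size which survives is the Hausdorff content. For a subset $K$ of a metric space and $d>0$, it is defined by
\[
\HH^d_\infty(K)=\inf\Big\{\sum_i r_i^d:\ K\text{ is covered by countably many open balls of radii }r_i\Big\}.
\]
Balls, distances and contents in $\Sg$ always refer to the \emph{intrinsic} metric. Our main result is the following.

\begin{thm}\label{thm1}
Let $0\le k\le n-1$ and let $\Sg^n$ be a closed immersed $k$-convex hypersurface in $\R^{n+1}$. Then
\begin{equation}\label{boxing}
\HH^{n-k}_\infty(\Sg)\le C\int_\Sg\s_k\,da,
\end{equation}
where $C$ depends only on $n$.
\end{thm}

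No star-shapedness, embeddedness or topological condition is required. When $\Sg$ bounds a domain, the same estimate holds for the whole domain.

\begin{thm}\label{thm2}
Let $0\le k\le n-1$ and let $\Omega\subset\R^{n+1}$ be a smooth bounded $k$-convex domain. Then $\overline\Omega$ can be covered by finitely many Euclidean balls whose radii satisfy
\[
\sum_i r_i^{\,n-k}\le C(n)\int_{\partial\Omega}\s_k\,da .
\]
\end{thm}

For $k=0$, Theorem~\ref{thm2} is the boxing inequality of Gustin \cite{Gus60}. For $k=1$, Theorem~\ref{thm1} can be derived from the Michael--Simon inequality \cite{MS73} by the covering method of Topping \cite{Top08}. For $k\ge2$ we know of no earlier bound of this kind beyond the convex case. On the ellipsoids above, the two sides of \eqref{boxing} remain comparable as $\ve\to0$.

The proof yields an inequality, \eqref{global} below, in which the content bounds the ratio of two consecutive total mean curvatures. Together with Theorem~\ref{thm1} it gives the following by-product, which is used in the proof of Theorem~\ref{thm3}.

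\begin{cor}\label{cor}
Let $1\le k\le n-1$. Inequality \eqref{AF} holds with $C=C(n)$ for every closed immersed $k$-convex hypersurface.
\end{cor}

The proof of Theorem~\ref{thm1} rests on a weighted Minkowski formula. It bounds the integral of $\langle T_{j-1},D^2V\rangle$ in terms of $\s_j$, where $T_{j-1}$ is a Newton tensor and $V$ is any convex $1$-Lipschitz function on $\R^{n+1}$. The difficulty is that $T_{j-1}$ may degenerate: it is bounded below by a multiple of $\s_{j-1}$ only on a subspace of dimension $d=n-j+1$, which varies from point to point. We therefore construct a weight whose Hessian is large, on average, on \emph{every} $d$-plane. It is a mollified Brenier potential for the transport of the measure $\s_{j-1}\,da$ to the unit ball of $\R^{n+1}$, and the size of its Hessian is governed by the $d$-dimensional content. A choice of scale then carries the content bound from one order to the next. Only $T_0,\dots,T_{k-1}$ occur, which is why $k$-convexity is enough.

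Optimal transport was applied to Sobolev inequalities on submanifolds by Castillon \cite{Cas10}, and to quermassintegrals in \cite{CW13,CW14,Qiu15}. For the first variation of a varifold, related isoperimetric inequalities without a lower density bound were proved by Menne and Scharrer \cite{MS18}.

\subsection{Diameter and compactness}\

Topping \cite{Top08} proved that the intrinsic diameter of a closed connected $n$-dimensional submanifold of Euclidean space is at most $C(n)\int|H|^{n-1}da$. For surfaces in $\R^3$, the sharp bound for the extrinsic diameter was recently found by Topping \cite{Top26} in the embedded case and by Miura \cite{Miu26} in the immersed case.

When $n\ge3$, the quantity $\int|H|^{n-1}da$ blows up on smooth approximations of a convex polytope. For convex bodies the natural quantity is instead $\int\s_{n-1}\,da$, a multiple of the mean width. We show that it remains the right one for $(n-1)$-convex hypersurfaces.

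\begin{thm}\label{thm3}
Let $\Sg^n$ be a closed connected immersed $(n-1)$-convex hypersurface in $\R^{n+1}$, and put $\Lambda=\int_\Sg\s_{n-1}\,da$. Then
\begin{equation}\label{diam}
\diam\Sg\le C(n)\,\Lambda .
\end{equation}
Moreover, for $0<\rho\le\diam\Sg$, the hypersurface is covered by at most $C(n)(\Lambda/\rho)^n$ intrinsic balls of radius $\rho$. In particular, the class of such hypersurfaces with $\Lambda\le\Lambda_0$ is precompact in the Gromov--Hausdorff topology.
\end{thm}

By Maclaurin's inequality, \eqref{diam} implies Topping's estimate, up to the constant, on this class of hypersurfaces. No such bound holds for $\s_k$ with $k\le n-2$, as ellipsoids with a single long axis show.

\begin{rem}
The scalar curvature of $\Sg$ is $2\s_2$. If it is positive, then $\s_1^2=|\kappa|^2+2\s_2>0$, so $\Sg$ is $2$-convex for a suitable choice of normal. Theorem~\ref{thm3} thus says that the intrinsic diameter of a closed connected hypersurface of positive scalar curvature in $\R^4$ is at most a universal constant times its total scalar curvature.
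\end{rem}

\begin{rem}
Our constants are not optimal. In particular, we do not prove \eqref{AF} with the constant of the ball, and we do not determine the best constant in \eqref{diam}.
\end{rem}

Section~\ref{sec2} contains the facts about Newton tensors that we use and the weighted Minkowski formula. In Section~\ref{sec3} we construct the weight and derive the key inequality. The theorems are proved in Section~\ref{sec4}.

\section{Newton tensors and a weighted Minkowski formula}\label{sec2}

We write $\n$ and $\dv$ for the covariant derivative and the divergence on $\Sg$, and $D$ for the derivative in $\R^{n+1}$. The open intrinsic ball is denoted by $B_r(x)$, the open Euclidean ball by $\BB_r(y)$, and the volume of the unit ball of $\R^N$ by $\omega_N$. The letters $C$ and $c$ stand for positive constants depending only on $n$.

Let $h=d\nu$ be the shape operator. The Newton tensors are defined by $T_0=I$ and $T_j=\s_jI-hT_{j-1}$. In a principal frame $e_1,\dots,e_n$, the tensor $T_{j-1}$ is diagonal with entries $\partial\s_j/\partial\kappa_i$. For $1\le j\le n$ we have (see \cite{Rei73})
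\begin{equation}\label{newton}
\dv T_{j-1}=0,\qquad \tr T_{j-1}=(n-j+1)\s_{j-1},\qquad \langle T_{j-1},h\rangle=j\s_j .
\end{equation}

The first assertion of the next lemma is the standard ellipticity of $\s_j$. The second is due to Lin and Trudinger.

\begin{lem}[{\cite[Thm.~1]{LT94}}]\label{lem-LT}
There is $\theta=\theta(n)>0$ with the following property. Let $1\le j\le n$, and suppose that $\kappa_1\ge\dots\ge\kappa_n$ and $\s_1,\dots,\s_j\ge0$. Then
\[
\frac{\partial\s_j}{\partial\kappa_i}\ge0\quad\text{for all }i,\qquad\qquad
\frac{\partial\s_j}{\partial\kappa_i}\ge\theta\,\s_{j-1}\quad\text{for }i\ge j .
\]
\end{lem}

The lemma is usually stated for $\s_1,\dots,\s_j>0$. The form above follows by adding $\ve>0$ to each $\kappa_i$ and letting $\ve\to0$.

For a symmetric $(n+1)\times(n+1)$ matrix $A$ and $1\le d\le n$, let $L_d(A)$ be the sum of the $d$ smallest eigenvalues of $A$. Equivalently,
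\begin{equation}\label{Ld}
L_d(A)=\min\{\tr(A|_P):\ P\subset\R^{n+1}\text{ is a $d$-plane}\}.
\end{equation}
Hence $L_d$ is concave, positively homogeneous and nondecreasing.

\begin{prop}\label{prop-mink}
Let $1\le j\le n$ and $d=n-j+1$, and let $\Sg$ be $j$-convex. Let $V$ be a smooth convex function on $\R^{n+1}$ with $|DV|\le1$. Then every compactly supported Lipschitz function $\varphi\ge0$ on $\Sg$ satisfies
\begin{equation}\label{mink}
\theta\int_\Sg\varphi\,\s_{j-1}\,L_d\big(D^2V(X)\big)\,da\le n\int_\Sg\big(\varphi\,\s_j+|\n\varphi|\,\s_{j-1}\big)\,da .
\end{equation}
\end{prop}

\begin{proof}
Put $u=V\circ X$. The Gauss formula gives $\n^2u=D^2V|_{T\Sg}-\langle DV,\nu\rangle h$. By \eqref{newton},
\[
\dv(T_{j-1}\n u)=\langle T_{j-1},D^2V|_{T\Sg}\rangle-j\s_j\langle DV,\nu\rangle .
\]
Multiplying by $\varphi$ and integrating, we obtain the weighted Minkowski formula
\begin{equation}\label{identity}
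\int_\Sg\varphi\,\langle T_{j-1},D^2V|_{T\Sg}\rangle\,da
=j\int_\Sg\varphi\,\s_j\langle DV,\nu\rangle\,da-\int_\Sg\langle T_{j-1}\n u,\n\varphi\rangle\,da .
\end{equation}
Lemma~\ref{lem-LT} and \eqref{newton} show that $0\le T_{j-1}\le d\,\s_{j-1}I$. Since $|\n u|\le1$ and $\s_j\ge0$, the right side of \eqref{identity} is at most the right side of \eqref{mink}.

At a given point, order the principal directions as in Lemma~\ref{lem-LT}. As $D^2V\ge0$, that lemma and \eqref{Ld} give
\[
\langle T_{j-1},D^2V|_{T\Sg}\rangle\ge\theta\,\s_{j-1}\sum_{i=j}^nD^2V(e_i,e_i)\ge\theta\,\s_{j-1}\,L_d(D^2V).
\]
This proves \eqref{mink}.
\end{proof}

\section{A convex weight adapted to a measure}\label{sec3}

In this section we write $N=n+1$, and we fix an even, nonnegative, smooth mollifier $\eta_\ve$ supported in $\BB_\ve(0)$. For a convex function $\psi$ on $\R^N$, the symbol $D^2\psi$ denotes the Hessian in the sense of Alexandrov. The distributional Hessian of $\psi$ is a measure with values in the nonnegative matrices, and $D^2\psi$ is the density of its absolutely continuous part \cite[Ch.~6]{EG92}. Consequently,
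\begin{equation}\label{moll}
D^2(\eta_\ve*\psi)\ge\eta_\ve*D^2\psi\quad\text{on }\R^N .
\end{equation}

\subsection{Hessians of convex Lipschitz functions}\

For a symmetric matrix $A$, let $\s_j(A)$ be the $j$th elementary symmetric function of its eigenvalues. The following estimate is a simple case of the Steiner formula for convex functions \cite{Col97}. We include the proof.

\begin{lem}\label{lem-hess}
Let $\psi:\R^N\to\R$ be convex and $1$-Lipschitz. For every ball $\BB_r(y_0)$ and $0\le j\le N$,
\[
\int_{\BB_r(y_0)}\s_j(D^2\psi)\,dy\le2^N\omega_N\,r^{N-j}.
\]
\end{lem}

\begin{proof}
Suppose first that $\psi$ is smooth. The map $y\mapsto y+rD\psi(y)$ is strictly monotone, hence injective, and it sends $\BB_r(y_0)$ into $\BB_{2r}(y_0)$. Its Jacobian is $\det(I+rD^2\psi)\ge r^j\s_j(D^2\psi)$. The estimate follows by a change of variables.

In general, apply this to $\eta_\ve*\psi$. The function $\s_j$ is nondecreasing on nonnegative matrices, and $\eta_\ve*D^2\psi\to D^2\psi$ almost everywhere. We conclude by \eqref{moll} and Fatou's lemma.
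\end{proof}

\subsection{Construction of the weight}\

We use the following form of the theorems of Brenier \cite{Bre91} and McCann \cite[Thm.~4.4]{McC97}. Let $f$ be a compactly supported probability density on $\R^N$. There is a convex $1$-Lipschitz function $\psi$ on $\R^N$ whose gradient pushes $f\,dy$ forward to the normalized Lebesgue measure on $\BB_1(0)$, and
\begin{equation}\label{MA}
\det D^2\psi=\omega_N f\quad\text{almost everywhere on }\{f>0\}.
\end{equation}
(To make the Brenier potential globally $1$-Lipschitz, replace it by the supremum of its supporting affine functions with slope in the closed unit ball.)

\begin{prop}\label{prop-weight}
Let $1\le d\le n$, and let $\mu$ be a finite nonzero Borel measure on $\R^N$. Suppose that the support of $\mu$ is contained in a finite union of open balls $\BB_{r_i}(y_i)$, and put $S=\sum_ir_i^d$. Then there is a smooth convex function $V$ on $\R^N$ with $|DV|\le1$ such that
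\begin{equation}\label{weight}
\int L_d(D^2V)\,d\mu\ge2^{-(N+2)}\,S^{-1/d}\,\mu(\R^N).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\mu(\R^N)=1$. The support of $\mu$ is compact. Hence we can fix $\ve>0$ so small that the probability density $f=\eta_\ve*\mu$ is also supported in the union of the balls. Let $\psi$ be the convex function in \eqref{MA}, and set
\[
V=\eta_\ve*\psi .
\]
Then $V$ is smooth, convex and $1$-Lipschitz. By \eqref{moll} and the properties of $L_d$, we have $L_d(D^2V)\ge\eta_\ve*L_d(D^2\psi)$. Since $\eta_\ve$ is even,
\begin{equation}\label{transfer}
\int L_d(D^2V)\,d\mu\ge\int L_d(D^2\psi)\,f\,dy .
\end{equation}

Let $0\le\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $D^2\psi$. Almost everywhere on $\{f>0\}$, \eqref{MA} gives
\[
\omega_Nf=(\lambda_1\cdots\lambda_d)(\lambda_{d+1}\cdots\lambda_N)\le L_d(D^2\psi)^d\,\s_{N-d}(D^2\psi).
\]
For $t>0$ put $G_t=\{f>0,\ L_d(D^2\psi)\le t\}$. Integrating over $G_t$ and applying Lemma~\ref{lem-hess} in each ball, we find
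\[
\omega_N\int_{G_t}f\,dy\le t^d\sum_i\int_{\BB_{r_i}(y_i)}\s_{N-d}(D^2\psi)\,dy\le2^N\omega_N\,t^dS .
\]
Choose $t=(2^{N+1}S)^{-1/d}$. Then $\int_{G_t}f\,dy\le\frac12$, and therefore
\[
\int L_d(D^2\psi)\,f\,dy\ge\frac t2\ge2^{-(N+2)}S^{-1/d}.
\]
Together with \eqref{transfer}, this proves \eqref{weight}.
\end{proof}

Inserting this weight into the Minkowski formula gives the key inequality.

\begin{prop}\label{prop-key}
Let $1\le j\le n$ and $d=n-j+1$, and let $\Sg$ be $j$-convex. Let $K\subset\Sg$ be compact, and let $\varphi\ge0$ be a compactly supported Lipschitz function with $\varphi\ge1$ on $K$. Then
\begin{equation}\label{key}
\int_K\s_{j-1}\,da\le C\,\HH^d_\infty(K)^{1/d}\int_\Sg\big(\varphi\,\s_j+|\n\varphi|\,\s_{j-1}\big)\,da .
\end{equation}
\end{prop}

\begin{proof}
Let $\mu$ be the push-forward under $X$ of the measure $\s_{j-1}\,da$ restricted to $K$. We may assume that $\mu\ne0$. Take any cover of $K$ by balls $B_{r_i}(x_i)$. By compactness we may assume that it is finite. Since $X$ does not increase distances, the Euclidean balls $\BB_{r_i}(X(x_i))$ cover the compact set $X(K)$, which contains the support of $\mu$.

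Let $V$ be given by Proposition~\ref{prop-weight}. Then
\[
2^{-(N+2)}\Big(\sum_ir_i^d\Big)^{-1/d}\int_K\s_{j-1}\,da
\le\int_\Sg\varphi\,\s_{j-1}\,L_d\big(D^2V(X)\big)\,da .
\]
Apply \eqref{mink} to the right side and take the infimum over all covers. This gives \eqref{key} with $C=2^{n+3}n/\theta$.
\end{proof}

\section{Proofs of Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec4}

For $x\in\Sg$ and $r>0$, define the scale-invariant quantities
\[
m_j(x,r)=r^{j-n}\int_{B_r(x)}\s_j\,da,\qquad Q_k(x,r)=\sum_{j=0}^km_j(x,r).
\]
As $r\to0$, we have $m_0(x,r)\to\omega_n$ and $m_j(x,r)\to0$ for $j\ge1$. On a $k$-convex hypersurface, all the terms of $Q_k$ are nonnegative.

The theorems will be deduced from the following local statement. It says that $Q_k$ can become small only if the curvature of top order concentrates at some smaller scale.

\begin{prop}\label{prop-local}
For $0\le k\le n-1$ there is $\ve_k=\ve_k(n)>0$ with the following property. If $\Sg$ is a complete $k$-convex hypersurface and $Q_k(x,R)\le\ve_k$, then
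\[
m_k(x,r)\ge\ve_k\quad\text{for some }r\in(0,R].
\]
\end{prop}

The proof is by induction on $k$. The induction hypothesis enters through the next lemma.

\begin{lem}\label{lem-cover}
Let $0\le i\le n-1$, and suppose that Proposition~\ref{prop-local} holds for $k=i$. If $\Sg$ is complete and $i$-convex, and $Q_i(x,4r)\le4^{-n}\ve_i$, then
\[
\HH^{n-i}_\infty\big(\overline{B_r(x)}\big)\le\frac{5^n}{\ve_i}\int_{B_{4r}(x)}\s_i\,da .
\]
\end{lem}

\begin{proof}
For $y\in\overline{B_r(x)}$ we have $B_r(y)\subset B_{4r}(x)$, so that $Q_i(y,r)\le4^nQ_i(x,4r)\le\ve_i$. Hence there is $r_y\in(0,r]$ with
\[
\ve_i\,r_y^{\,n-i}\le\int_{B_{r_y}(y)}\s_i\,da .
\]
By the Vitali covering lemma, there is a countable disjoint subfamily of the balls $B_{r_y}(y)$ such that the concentric balls with five times the radius cover $\overline{B_r(x)}$. The selected balls lie in $B_{4r}(x)$, and $\s_i\ge0$. Summing the last inequality over them proves the lemma.
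\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
For $k=0$ take $\ve_0=\omega_n/2$. Let $k\ge1$, and assume that the proposition holds for all smaller indices. Fix $\delta>0$ such that
\[
\delta\le1,\qquad\delta<\omega_n,\qquad\delta\le4^{-n}\ve_i\quad(0\le i<k).
\]
One more smallness condition on $\delta$, depending only on $n$, will be imposed below.

Suppose that $Q_k(x,R)\le\delta$. Since $Q_k(x,4^{-l}R)\to\omega_n>\delta$ as $l\to\infty$, there is a least integer $l\ge1$ with $Q_k(x,4^{-l}R)>\delta$. The radius $r=4^{-l}R$ then satisfies
\begin{equation}\label{stop}
Q_k(x,r)>\delta,\qquad Q_k(x,4r)\le\delta .
\end{equation}
We show that the terms of order less than $k$ contribute little to $Q_k(x,r)$.

Fix $i$ with $0\le i<k$, and put $K=\overline{B_r(x)}$. This set is compact because $\Sg$ is complete. We have $Q_i(x,4r)\le\delta\le4^{-n}\ve_i$, so Lemma~\ref{lem-cover} gives $\HH^{n-i}_\infty(K)\le C\delta\,r^{n-i}$. As $\delta\le1$, it follows that
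\begin{equation}\label{small-content}
\HH^{n-i}_\infty(K)^{1/(n-i)}\le C\,\delta^{1/n}\,r .
\end{equation}

Let $\varphi=\min\{1,(2-\dist(x,\cdot)/r)_+\}$. This function equals $1$ on $K$, vanishes outside $B_{2r}(x)$, and satisfies $|\n\varphi|\le1/r$. Since $i+1\le k$, the second inequality in \eqref{stop} yields
\begin{equation}\label{small-curv}
\int_\Sg\big(\varphi\,\s_{i+1}+|\n\varphi|\,\s_i\big)\,da
\le4^nr^{n-i-1}\big(m_{i+1}(x,4r)+m_i(x,4r)\big)\le4^n\delta\,r^{n-i-1}.
\end{equation}
The hypersurface is $(i+1)$-convex, so Proposition~\ref{prop-key} applies with $j=i+1$ and $d=n-i$. With \eqref{small-content} and \eqref{small-curv}, it gives
\[
m_i(x,r)\le C\,\delta^{1+1/n}.
\]
The constant here involves only $n$ and $\ve_0,\dots,\ve_{k-1}$. We now require that $kC\delta^{1/n}\le\frac12$. Then $\sum_{i<k}m_i(x,r)\le\delta/2$, and the first inequality in \eqref{stop} shows that $m_k(x,r)>\delta/2$. The proposition therefore holds with $\ve_k=\delta/2$.
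\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $\Sg$ is closed and $k<n$, we have $Q_k(x,R)\to0$ as $R\to\infty$. By Proposition~\ref{prop-local}, every $x\in\Sg$ has a radius $r_x>0$ with
\[
\ve_k\,r_x^{\,n-k}\le\int_{B_{r_x}(x)}\s_k\,da .
\]
In particular the radii are bounded. Choose a disjoint subfamily by the Vitali covering lemma and sum over it. We obtain
\[
\HH^{n-k}_\infty(\Sg)\le\frac{5^n}{\ve_k}\int_\Sg\s_k\,da. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Put $d=n-k+1$. Proposition~\ref{prop-key} with $j=k$, $K=\Sg$ and $\varphi=1$ reads
\begin{equation}\label{global}
\int_\Sg\s_{k-1}\,da\le C\,\HH^{d}_\infty(\Sg)^{1/d}\int_\Sg\s_k\,da .
\end{equation}
Theorem~\ref{thm1} with index $k-1$ gives $\HH^d_\infty(\Sg)\le C\int_\Sg\s_{k-1}\,da$. Hence
\[
\Big(\int_\Sg\s_{k-1}\,da\Big)^{(d-1)/d}\le C\int_\Sg\s_k\,da,
\]
which is \eqref{AF}.
\end{proof}

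\begin{proof}[Proof of Theorem~\ref{thm2}]
Put $d=n-k$. By Theorem~\ref{thm1} and compactness, $\partial\Omega$ is covered by finitely many open Euclidean balls $\BB_i$ whose radii satisfy
\[
S:=\sum_ir_i^d\le C\int_{\partial\Omega}\s_k\,da .
\]
We pass to a cover of $\Omega$ by the usual half-density argument from the proof of Gustin's inequality. Let $2\BB_i$ be the concentric ball of radius $2r_i$, and let $\Omega'=\Omega\setminus\bigcup_i2\BB_i$.

Fix $y\in\Omega'$. By continuity, there is $s=s(y)>0$ such that $\Omega$ occupies exactly half the volume of $\BB_s(y)$. These radii are bounded, because $\Omega$ has finite volume. Let $I(y)$ be the set of indices $i$ for which $\BB_i$ meets $\BB_s(y)$. If $r_i\ge s$ for some $i\in I(y)$, then $y\in2\BB_i$, which is excluded. Thus
\[
r_i<s\quad\text{and}\quad\BB_i\subset\BB_{3s}(y)\qquad\text{for all }i\in I(y).
\]

We claim that $\tau:=\sum_{i\in I(y)}(r_i/s)^d\ge c$. We may assume that $\tau\le\frac14$. Consider $E=\Omega\cup\bigcup_{i\in I(y)}\BB_i$. Since $\sum_{i\in I(y)}(r_i/s)^{n+1}\le\tau$, the set $E$ occupies between $\frac12$ and $\frac34$ of the volume of $\BB_s(y)$. Every point of $\partial\Omega\cap\BB_s(y)$ is interior to $E$, so $\partial E\cap\BB_s(y)$ is contained in the spheres $\partial\BB_i$ with $i\in I(y)$. The relative isoperimetric inequality in $\BB_s(y)$ \cite[Ch.~5]{EG92} now gives
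\[
c\,s^n\le\sum_{i\in I(y)}r_i^n\le\tau s^n,
\]
which proves the claim.

By the Vitali covering lemma, there are disjoint balls $\BB_{3s_l}(y_l)$, with $y_l\in\Omega'$ and $s_l=s(y_l)$, such that the balls $\BB_{15s_l}(y_l)$ cover $\Omega'$. The index sets $I(y_l)$ are then disjoint, and the claim shows that $\sum_ls_l^d\le S/c$. The balls $2\BB_i$ and $\BB_{15s_l}(y_l)$ together cover $\overline\Omega$. A finite subcover has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The function $\dist(x,\cdot)$ maps a ball of radius $r$ into an interval of length $2r$. Since $\Sg$ is closed and connected, it follows that
\begin{equation}\label{one-content}
\HH^1_\infty(\Sg)\ge\frac12\diam\Sg,\qquad
\HH^1_\infty\big(\overline{B_r(x)}\big)\ge\frac r2\quad\text{for }0<r\le\frac12\diam\Sg .
\end{equation}
The first inequality and Theorem~\ref{thm1} with $k=n-1$ prove \eqref{diam}.

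Next we show that
\begin{equation}\label{noncollapse}
Q_{n-1}(x,t)\ge c\qquad\text{for all }x\in\Sg\text{ and }0<t\le\diam\Sg .
\end{equation}
This is clear if $Q_{n-1}(x,t)>4^{-n}\ve_{n-1}$. Otherwise Lemma~\ref{lem-cover} applies with $i=n-1$ and $r=t/4$. Together with \eqref{one-content}, it gives
\[
\frac t8\le\frac{5^n}{\ve_{n-1}}\int_{B_t(x)}\s_{n-1}\,da=\frac{5^n}{\ve_{n-1}}\,t\,m_{n-1}(x,t),
\]
and \eqref{noncollapse} follows in this case too.

Now let $0<\rho\le\diam\Sg$, and choose a maximal set of points $x_1,\dots,x_J$ with mutual distances at least $\rho$. The balls $B_\rho(x_l)$ cover $\Sg$, and the balls $B_{\rho/2}(x_l)$ are disjoint. Summing \eqref{noncollapse} over the latter, we get
\[
J\le C\sum_{j=0}^{n-1}\rho^{\,j-n}\int_\Sg\s_j\,da .
\]
Repeated use of Corollary~\ref{cor} gives $\int_\Sg\s_j\,da\le C\Lambda^{n-j}$ for $0\le j\le n-1$. Also $\rho\le C\Lambda$ by \eqref{diam}. Hence $J\le C(\Lambda/\rho)^n$.

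Thus the hypersurfaces with $\Lambda\le\Lambda_0$ have uniformly bounded diameter and uniformly bounded covering numbers at each scale. Gromov's compactness criterion \cite[Thm.~7.4.15]{BBI01} completes the proof.
\end{proof}

\end{document}
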